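\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbf X}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathrm N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ht}{\mathrm{ht}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sob}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
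\newcommand{\lle}{\preccurlyeq}

\begin{document}
\title{The subconvexity exponent for $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any number field, uniformly in all aspects and for arbitrary central characters, we prove that $L(\pi,1/2)\ll C(\pi)^{1/4-1/64}$ and $L(\pi_1\otimes\pi_2,1/2)\ll_{\pi_2}C(\pi_1)^{1/2-1/32}$ for automorphic representations of $\GL_2$. The best savings previously available in this generality were $1/120$ and $1/60$. The main ingredient is a mean value theorem for character twists, taken over all the levels that the amplifier produces.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The subconvexity exponent}
Fix a number field $F$, with ad\`ele ring $\A$. By an automorphic representation $\pi$ of $\GL_2(\A)$ we mean a unitary cuspidal one, or a sum $\chi_1\boxplus\chi_2$ of unitary characters. Its analytic conductor is $C(\pi)$. Michel and Venkatesh \cite{MV} showed that the convexity bounds for $L(\pi,1/2)$ and $L(\pi_1\otimes\pi_2,1/2)$ can be lowered by a power of the conductor, however the conductor grows. This paper is about the size of that power.

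Let $\theta\le1/8$ be an admissible exponent towards the Ramanujan conjecture for $\GL_2$ over $F$, and put
$$\delta=\frac{3-2\theta}{88}.$$
By \cite{BB} one may take $\theta=7/64$, which gives $\delta=89/2816>1/32$.

\begin{Theorem}\label{T1}
For every automorphic representation $\pi$ of $\GL_2(\A)$ and every $\eps>0$,
$$L(\pi,1/2)\ll_{F,\eps}C(\pi)^{1/4-\delta/2+\eps}.$$
In particular $L(\pi,1/2)\ll_F C(\pi)^{1/4-1/64}$.
\end{Theorem}

This is the Eisenstein case of the following statement.

\begin{Theorem}\label{T2}
For every $\eps>0$ there is $A=A(F,\eps)$ such that, for all automorphic representations $\pi_1,\pi_2$ of $\GL_2(\A)$,
$$L(\pi_1\otimes\pi_2,1/2)\ll_{F,\eps}C(\pi_2)^A\,C(\pi_1)^{1/2-\delta+\eps}.$$
In particular the exponent $1/2-1/32$ is admissible.
\end{Theorem}

\begin{Rem}
The central characters are unrestricted, so the theorems cover the whole critical line, including the points where the conductor drops. For example, $L(f,1/2+it_f)\ll(1+|t_f|)^{1/4-1/64}$ for a Hecke--Maass form of level one with spectral parameter $t_f$. The implied constants are ineffective, and we do not track their dependence on $F$.
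\end{Rem}

\begin{Rem}
The difficult case is that of a highly ramified central character. Over $\mathbb Q$ it was first treated in \cite{DFI,Mi,HM}. For the standard $L$-function, savings of $1/1889$ in the level aspect and $1/128$ at prime level were obtained in \cite{BHM} and \cite{BK2}. Uniformly over number fields, the savings in the exponent are as follows.
\begin{center}
\begin{tabular}{l|c|c}
 & $L(\pi,1/2)$ & $L(\pi_1\otimes\pi_2,1/2)$\\ \hline
Michel--Venkatesh \cite{MV} & unspecified & unspecified\\
Wu \cite{Wu2} & $5/2048$ & \\
Humphries--Yang \cite{HY} & & $1/64$\\
Yang \cite{Y2} & $1/120$ & $1/60$\\
This paper & $1/63.3$ & $1/31.7$
\end{tabular}
\end{center}
For quadratic central characters \cite{Y2} saves $1/80$, which Theorem \ref{T1} also improves.

When the central character is \emph{fixed}, the larger saving $(1-2\theta)/24$ is known for $L(\pi,1/2)$ \cite{BK1,Y2}. One would like to have that exponent for all central characters. We do not reach it.
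\end{Rem}

\subsubsection{An outline of the proof}
Put $Q=C(\pi_1)$, and let $\omega$ be the inverse of the product of the two central characters. Suppose that $C(\omega)\approx Q$. The method of \cite{MV}, amplified by primes of norm about $P=Q^{2\delta}$, leads roughly to
$$\frac{|L(\pi_1\otimes\pi_2,\frac12)|^2}{Q}\lesssim\frac1P+Q^{-1/2}\,\E_\ell\sum_\sigma a_\sigma\,L(\sigma,\tfrac12)\,|L(\sigma\otimes\omega,\tfrac12)|.$$
Here $\E_\ell$ is an average over $\ell=\fp_1^2\fp_2^2$, the representations $\sigma$ of $\mathrm{PGL}_2$ have conductor $\ell$, and $\sum a_\sigma^2\lesssim1$. The importance of these square conductors is emphasized in \cite{Y2}. The exponents in the table come from bounding the last factor for one $\sigma$ at a time. We apply Cauchy--Schwarz instead, and prove
$$\E_\ell\sum_\sigma|L(\sigma\otimes\omega,\tfrac12)|^2\lesssim QP^{-8/3},\qquad \E_\ell\sum_\sigma a_\sigma^2L(\sigma,\tfrac12)^2\lesssim P^{2/3}.$$

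To explain the first estimate, let $F=\mathbb Q$. By duality we must bound $\sum_{a\bmod Q}\omega(a)\Psi(a/Q+iy)$, where $\Psi=\sum_\ell\Psi_\ell$ and $\Psi_\ell$ is an arbitrary combination of newforms of level $\ell$. Cauchy--Schwarz removes $\omega$. The $\Psi_\ell$ are orthogonal, and they stay nearly so on the points $a/Q+iy$, because these points are equidistributed. Thus all the levels together cost no more than a single convexity bound. We gain a further factor by amplifying along the torus, as in \cite{Ve,Wu1}. The use of orthogonality between levels is in the spirit of Duke and Kowalski \cite{DK}. Our way of reducing the influence of $\theta$ resembles that of Blomer and Mili\'cevi\'c \cite{BM}.

The second estimate uses $L(\sigma,1/2)\ge0$ twice. We bound $\sum a_\sigma^2L(\sigma,1/2)$, which is a version of the fifth moment of \cite{KY,BK1}. We also need the Weyl bound for $L(\sigma,1/2)$, which comes from a cubic moment in the manner of Conrey and Iwaniec \cite{CI}. Individual bounds of this kind are proved in \cite{PY,HPY,WX} under restrictions on $F$. We need only an average over $\ell$, and this has a short proof over any field.

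\subsubsection{Structure of the paper}
Section 2 proves an equidistribution estimate with explicit dependence on the level. Section 3 contains the local computations at the amplifying primes. Section 4 treats $L(\sigma,1/2)$. Section 5 proves the mean value theorem for twists, and then Theorems \ref{T1} and \ref{T2}. The test vectors and the regularization are taken from \cite{MV}.

\section{Estimates on the adelic quotient}

\subsection{Notation}

\subsubsection{Asymptotics}
We work along a sequence of data for which $Q\to\infty$. All conductors, levels, lengths and Sobolev norms are $Q^{O(1)}$. We write $A\lle B$ for $|A|\le Q^{o(1)}B$. A quantity is \emph{negligible} if it is $O(Q^{-c})$ for every fixed $c$, and such errors are dropped without comment. If a truncation at $Q^\eps$ has negligible cost for each fixed $\eps>0$, so does a truncation at a suitable $Q^{o(1)}$. The symbol $\E$ denotes an average.

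\subsubsection{Functions}
Let $G=\mathrm{PGL}_2$ and $\X=G(F)\backslash G(\A)$. The elements $a(y),n(x),w$, the groups $K_v,K_0(\fd)$ and the character $\psi$ have their usual meanings. We write $f^g$ for the right translate of $f$ by $g$.

Let $S$ be a finite set of places containing the archimedean ones, the divisors of the discriminant, and all primes of norm below a large constant. We assume that the product of the norms of its primes is $\lle1$. A function has \emph{level $\fd$} if it is invariant under $K_0(\fd)$ outside $S$, and under a subgroup of index $\lle1$ of the product of the $K_v$ at the finite places of $S$.

Let $\Sob_d$ be the $L^2$-Sobolev norm of order $d$ at the archimedean places. We write $\Sob$ when $d$ is fixed but unspecified. We call $f$ \emph{tame of size $s$} if $\Sob_d(f)\lle s$ for every fixed $d$.

The height $\Ht(x)$ is the largest $|y|$ for which $x$ is represented by some $n\,a(y)k$. Suppose that $f$ has level $\fd_1\fd_2$, with $\fd_1,\fd_2$ coprime, and is tame of size $s$. Then
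\begin{equation}\label{sup}
\int_{\prod_{\fp\mid\fd_1}K_\fp}|f(xk)|^2dk\lle s^2\,\N\fd_2\,\Ht(x).
\end{equation}
This is Sobolev's inequality, since a bounded neighbourhood of $x$ covers its image in $\X$ at most $O(\Ht(x))$ times.

\subsubsection{The spectrum}
Let $\mathscr P$ be the projection onto the one-dimensional representations. If $f$ has a level, then $\mathscr Pf$ involves only quadratic characters unramified outside $S$, so $\|\mathscr Pf\|_\infty\lle\|f\|_1$. The rest of the spectrum is generic. We denote its Plancherel measure by $d\mu_P$ and the projection onto $\sigma$ by $\Pi_\sigma$. With $L^*$ as in \cite[\S2.2.2]{MV}, put
$$d\sigma=d\mu_P(\sigma)/L^*(\sigma,\Ad,1).$$

Fix $Z=Q^{o(1)}$. Let $\cF(\ell)$ be the set of generic $\sigma$, cuspidal or Eisenstein, that have conductor $\ell$ outside $S$ and satisfy $C(\sigma_S)\le Z$. For such $\sigma$ let $\phi_\sigma$ be the vector with the following Whittaker function. Outside $S$ it is the normalized new vector. At the finite places of $S$ it is $1_{\mathcal O_v^\times}$ in the Kirillov model. At the archimedean places it is a fixed non-negative function in $C_c^\infty(F_v^\times)$, equal to $1$ for $1/2\le|y|\le2$. Then $\phi_\sigma$ has level $\ell$ and is tame of size $L^*(\sigma,\Ad,1)^{1/2}$ \cite[\S\S2.2.2, 3.2.5]{MV}.

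\subsection{Mixing}
Let $\tau$ be a generic automorphic representation of $\GL_2$, with Hecke eigenvalues $\lambda_\tau$. At an unramified prime let $\vartheta_\tau(\fp)\in[1,\N\fp^\theta]$ be the larger absolute value of the two Satake parameters, and extend $\vartheta_\tau$ completely multiplicatively. The spherical matrix coefficient at $a(\varpi_\fp^k)$ is at most $(k+1)\vartheta_\tau(\fp^k)\N\fp^{-k/2}$. The Rankin--Selberg bounds for $\tau$ and its adjoint lift \cite{Br} give
\begin{equation}\label{RS}
\sum_{\N\fm\le x}|\lambda_\tau(\fm)|^2+\sum_{\N\fm\le x}\vartheta_\tau(\fm)^2+\sum_{\N\fp\le x}\vartheta_\tau(\fp)^4\ll_\eps x\,(xC(\tau))^\eps.
\end{equation}
The factor $C(\tau)^\eps$ is harmless in spectral expansions, because our vectors have Sobolev norms $Q^{O(1)}$.

\begin{Lemma}\label{mix}
Let $\fr$ run over a set of $\succcurlyeq R$ primes of norm $\asymp R$, at which $f\in L^2(\X)$ is spherical. If $|c_\fr|\le1$, then
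$$\bigl\|\E_\fr\,c_\fr f^{a(\varpi_\fr^{-1})}\bigr\|^2\lle R^{-1}\|f\|^2+\|\mathscr Pf\|^2.$$
\end{Lemma}
\begin{proof}
Expand the square in a generic constituent $\tau$. For $\fr\ne\fr'$ the matrix coefficient is $O(\vartheta_\tau(\fr\fr')/R)$. Now use \eqref{RS}.
\end{proof}

\subsection{Fourier coefficients}
For an id\`ele $z$, let $\nu_z(f)$ and $W_f(z)$ be the constant term and the Whittaker coefficient of $f$ at $a(z)$. The first two bounds below are forms of the spectral large sieve and of Iwaniec's density estimate.

\begin{Lemma}\label{four}
Let $f$ have level $\fd$, of norm $D$, and let $z_\fd$ be the component of $z$ at the primes dividing $\fd$. Then
\begin{align}
\sum_{h\in F^\times}|W_f(hz)|^2&\lle(1+|z|D)\,\Sob(f)^2,\label{fa}\\
|W_f(z)|^2&\lle\bigl(|z|D+|z/z_\fd|^{1/2}\bigr)\Sob(f)^2,\label{fb}\\
|\nu_z(f-\mathscr Pf)|^2&\lle|z|D\,\Sob(f)^2.\label{fc}
\end{align}
\end{Lemma}

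\begin{proof}
Let $\Omega$ be the product of a fixed compact neighbourhood of $1$ at infinity, the $K_v$ at the finite places of $S$, and $K_0(\fd)$ elsewhere. Put $\mathcal U=n(\A)a(z)\Omega$. By Sobolev's inequality and Parseval, the left side of \eqref{fa} is $\lle|z|D\sum_\partial\int_{n(F)\backslash\mathcal U}|\partial f|^2$, where $\partial$ runs over finitely many derivatives. Likewise the left side of \eqref{fb} is $\lle|z|D\sum_\partial\int_{n(\A)\backslash\mathcal U}|W_{\partial f}|^2$.

We determine the $\gamma\in n(F)\backslash G(F)$ that carry a given point of $\mathcal U$ into $\mathcal U$. There are $O(1)$ diagonal ones. The others have the form $a(\alpha)wn(\xi)$, and we use
$$a(\alpha)wn(zx)a(z)=n\Bigl(-\frac\alpha{zx}\Bigr)\,a\Bigl(\frac\alpha{zx^2}\Bigr)\begin{pmatrix}1&0\\1/x&1\end{pmatrix}.$$
Put $c_v=|\alpha/z^2|_v^{1/2}$, so that $\prod c_v=1/|z|$. We need $c_v\asymp\max(1,|x|_v)$, with equality at the finite places, and $c_v\ge|\fd|_v^{-1}$. The $c_v$ outside $S$ therefore define an ideal $\fc$ with $\fd\mid\fc$ and $\N\fc\ll1/|z|$. Each $\fc$ arises from $\lle1$ values of $\alpha$. For each $\alpha$, the element $\xi$ lies in an adelic box of volume $O(1)$. So $n(F)\backslash\mathcal U\to\X$ has multiplicity $\lle1+1/(|z|D)$, which proves \eqref{fa}.

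In \eqref{fb} we may assume that $z$ is integral outside $S$. The adjoint of $f\mapsto W_f|_{\mathcal U}$ is the formation of Poincar\'e series. Compose these two maps. By the identity above, the term $\alpha$ of the composite is $|z|$ times an integral over $x\in\A$. Outside $S$ this integral is a Kloosterman sum to modulus $\fc$, with phase $\psi(-zx-\alpha/(zx))$. Weil's bound makes it $\lle\N\fc^{1/2}\N(z,\fc)^{1/2}$. At $S$ we use only the volume of the domain, which is $\ll1/(|z|\N\fc)$. So the composite has norm on $L^\infty$ at most
$$\lle1+\sum_\fc\N\fc^{-1/2}\N(z,\fc)^{1/2}\lle1+D^{-1}|z|^{-1/2}|z_\fd|^{-1/2}.$$
It is self-adjoint, so the same bound holds on $L^2$. This proves \eqref{fb}.

Finally, $\nu_z(f-\mathscr Pf)$ is $|z|^{1/2}$ times an integral, over the Eisenstein spectrum, of values $\chi(z)f_\chi(1)$ of sections of level $\fd$. These vanish unless $\chi$ is unramified outside $S$. They are $\lle D^{1/2}C(\chi)^{-10}\Sob(f_\chi)$. Cauchy--Schwarz gives \eqref{fc}.
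\end{proof}

\subsection{Sparse horocycles}\label{sparse}
Let $S'\supset S$ be a finite set of places, the product of whose norms is $Q^{O(1)}$. Let $t\in F_{S'}^\times$ satisfy $|t_v|\ge1$ for all $v\in S'$, and put $T=|t|$. Choose a Schwartz function $\beta\ge0$ on $F_{S'}$ which is $\ge1$ on the unit polydisc and whose Fourier transform is supported there. At finite places we take the characteristic function of the inverse different. Put
$$\mu_y(f)=\int_{F_{S'}}f(a(y)n(tx))\,\beta(x)\,dx.$$
Classically, this is the average of $f$ over the points $a/T+i|y|$.

\begin{Prop}\label{equi}
Let $f$ have level $\fd$ prime to $S'$, of norm $D$, and let $|y|=1/N$. If $N<T$, then $\mu_y(f)=\hat\beta(0)\nu_y(f)$. In general,
$$|\mu_y(f)-\hat\beta(0)\nu_y(f)|^2\lle T^{-1+2\theta/3}\bigl(D+T^{1/2}+(N/T)^3\bigr)\Sob(f)^2.$$
\end{Prop}

\begin{proof}
The difference is $\sum_{h\ne0}\hat\beta(hyt)W_f(hy)$. Only those $h$ with $|hyt|_v\le1$ at every place contribute, and there are none if $N<T$.

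Sort the $h$ according to $|hy|_v$ for $v\in S'$ and $v\mid\fd$, dyadically at infinity. There are $\lle1$ classes. In each class $hy=zu_hm_h$, where $z$ is fixed and supported at these places, $u_h$ lies in a compact set, and $m_h$ represents an ideal $\fm_h$ prime to $S'\fd$. Moreover $T_1:=|z_{S'}|^{-1}\gg T$ and $\N\fm_h\asymp H$ for some $H\ll N/T$, and $h\mapsto\fm_h$ has bounded fibres. We separate $u_h$ by Mellin inversion on $F_S^\times$, at the cost of some derivatives. It remains to bound $W_{f'}(z)$, where $f'$ is obtained from $f$ by applying the Hecke operator with eigenvalues
$$Y_\tau=\sum_{\N\fm\asymp H,\ (\fm,S'\fd)=1}c_\fm\lambda_\tau(\fm)\N\fm^{-1/2},\qquad c_\fm\ll1.$$

Let $r_\tau(z)$ be the norm, with respect to $\Sob_d$, of $\phi\mapsto W_\phi(z)$ on the vectors of level $\fd$ in $\tau$. We must bound $\int|Y_\tau|^2r_\tau(z)^2d\mu_P$ for some large $d$. The dual form of \eqref{fb} gives
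\begin{equation}\label{m0}
\int r_\tau(z)^2d\mu_P\lle T_1^{-1}(D+T_1^{1/2}).
\end{equation}

At $v\in S'$, a local Whittaker function is bounded by $|z_v|^{1/2-\theta-\eps}$ times a Sobolev norm \cite[Prop.~3.2.3]{MV}. On the other hand, the vector chosen at $S$ in \S2.1.3 has value $1$ at the identity, and Sobolev norms polynomial in the conductor. Hence
$$r_\tau(z)\lle T_1^{-1/2+\theta}\,r'_\tau(z_\fd).$$
Here $r'_\tau$ is defined with any given Sobolev order and a larger level at $S$, and $d$ is taken large in terms of that order.

Integrating \eqref{fa} over the id\`ele classes of a given size, and using Sobolev's inequality on $F_S^\times$, we get $\sum_{\N\fm\le x}\N\fm\,|W_f(z_\fd m)|^2\lle(x+D)\Sob(f)^2$. The Hecke relations give $Y_\tau^3=\sum_{\N\fm\ll H^3}b_\fm\lambda_\tau(\fm)$ with $b_\fm\lle\N\fm^{-1/2}$. So, by duality,
\begin{equation}\label{m6}
\int|Y_\tau|^6r_\tau(z)^2d\mu_P\lle T_1^{-1+2\theta}(D+H^3).
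\end{equation}
Apply H\"older's inequality to \eqref{m0} and \eqref{m6}, with weights $2/3$ and $1/3$. The resulting bound decreases with $T_1$.
\end{proof}

\section{Local computations}

Here $\fp\notin S$ has norm $q$, and $\sigma$ is the component at $\fp$ of a generic automorphic representation of $G$.

\subsection{Old vectors}
Let $e\in\{1,2\}$ and $u=a(\varpi^{-e})$. The group $K_0(\fp^e)$ fixes a segment $x_0,\dots,x_e$ in the tree, with $x_e=ux_0$. Suppose that $\sigma$ has conductor $\fp^i$, with $i\le e$. For $0\le m\le e-i$, let $\mathbf e_m$ be the average over the group fixing $x_m,\dots,x_{m+i}$.

\begin{Lemma}\label{old}
Let $\phi\in\sigma$ be fixed by $K_0(\fp^e)$.
\begin{enumerate}
\item We have $\|\phi\|^2\ll\sum_m\|\mathbf e_m\phi\|^2$.
\item Let $\varphi$ be spherical in an unramified $\tau$. Then $\mathbf e_m(\varphi^u\otimes\bar\varphi)$ is a combination of tensors $\varphi^g\otimes\bar\varphi^{g'}$, with coefficients of total mass $\ll(\vartheta_\tau(\fp)q^{-1/2})^{e-i}$.
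\item Let $f$ be a spherical unit vector in a tempered principal series. Then the normalized trilinear form of \cite[\S3.4]{MV} is $\ll q^{-e/2}\|\phi\|$ on $\phi\otimes f^u\otimes\bar f$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The vectors fixed by $K_0(\fp^e)$ are spanned by $e-i+1$ translates of the new vector, the $m$th of which is fixed by $\mathbf e_m$. Their Gram matrix is $\mathrm{Id}+O(q^{\theta-1/2})$. This gives (1). It also gives, in the unitary Kirillov model,
\begin{equation}\label{l1}
\sum_{k\ge0}(k+1)|W_\phi(\varpi^k)|\ll\|\phi\|.
\end{equation}

If $m=0$ or $m=e-i$, then $\mathbf e_m$ acts on only one factor in (2), and the claim is a Hecke relation. Otherwise $e=2$, $i=0$, $m=1$, and we are averaging over pairs of distinct neighbours of $x_1$. The average over all pairs has mass $\ll\vartheta_\tau(\fp)^2/q$, and the diagonal has mass $\ll1/q$.

For (3), note that $f^u|_K=\sum_{j\le e}c_j1_{K_0(\fp^j)}$ with $c_j\ll q^{j-e/2}$. Insert this in the Rankin--Selberg integral. The $j$th term is $\ll q^{-e/2}\sum_k(k+1)|W_{\phi_j}(\varpi^k)|$, where $\phi_j$ is the average of $\phi$ over $K_0(\fp^j)$. Now use \eqref{l1}.
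\end{proof}

\subsection{Conductor $\fp^2$}\label{p2}
The group $K_0(\fp^2)$ is conjugate, by a diagonal element, to the group of matrices in $K$ that are diagonal modulo $\fp$. Call a vector \emph{centred} if the latter group fixes it. Suppose that $\sigma$ has conductor $\fp^2$, and let $\phi$ be a centred unit vector. It is unique up to a scalar, and $w\phi=\eps(\sigma,1/2)\phi$. Hence $\phi$ generates an irreducible representation $\rho$ of $G(\mathbb F_q)$. This has no vector fixed by a Borel subgroup, and $\dim\rho\asymp q$.

Put $k(\gamma)=\langle\phi,\gamma\phi\rangle$, extended by zero to the singular matrices in $M_2(\mathbb F_q)$. As a function on $K$, $(\dim\rho)k$ acts as an orthogonal projector onto a space of centred vectors. It kills one-dimensional representations, and generic ones of conductor other than $\fp^2$. Indeed, centred old vectors are sums of vectors fixed by Borel subgroups.

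\begin{Lemma}\label{ff}
We have $k(\gamma)\ll1/q$ if exactly one entry of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ vanishes. If exactly $j$ entries vanish, then
$$k(\gamma)=k^*(\gamma)+O(q^{\min(j-2,0)}),\qquad k^*(\gamma)=\sum_{\chi\ne1}\hat k(\chi)\chi(ad)\bar\chi(bc),$$
where $\chi$ runs over the characters of $\mathbb F_q^\times$ and $\sum|\hat k(\chi)|^2\ll1/q$.
\end{Lemma}

\begin{proof}
The vector $\sum_xn(x)\phi$ is fixed by the Borel subgroup, so it vanishes. Hence $k(n(x))=-1/(q-1)$ for $x\ne0$. Since $w\phi=\pm\phi$, the first claim follows. If $abcd\ne0$, then $k(\gamma)$ is a function $k(s)$ of $s=ad/bc$, and each $s\ne0,1$ accounts for $(q-1)^2$ elements of $G(\mathbb F_q)$. Schur orthogonality gives $\sum_s|k(s)|^2\ll1$. The relation $\sum_\gamma k(\gamma)=0$ gives $\sum_sk(s)\ll1/q$. Now expand $k(s)$ in characters.
\end{proof}

\section{Global computations}

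From now on $P$ is a fixed positive power of $Q$, and $\cP$ is a set of $\succcurlyeq P$ primes outside $S$ with norms in $[P,2P]$. The letters $\fp_1,\fp_2$ denote distinct elements of $\cP$. We abbreviate $L(\sigma,1/2)$ to $L(\sigma)$. For generic $\sigma$ on $G$ this number is non-negative \cite{Gu,LR}.

\subsection{Products of four forms}\label{prod}
Let $z_0$ be imaginary, with $1\lle|z_0|\le1$. We assume that $\pi_2$ is either cuspidal, unramified outside $S$ and of conductor $\lle1$, or else equal to $|\cdot|^{z_0}\boxplus|\cdot|^{-z_0}$. Write $\vartheta=\vartheta_{\pi_2}$. Let $\pi_3=1\boxplus\omega$, where
\begin{equation}\label{nons}
\omega^2\ne|\cdot|^{is}\quad\text{for all real }s\text{ with }|s|\le10|z_0|.
\end{equation}
Eisenstein series carry the canonical norms of \cite[\S2.2.2]{MV}. Divergent integrals and projections are regularized as in \cite[\S4.3]{MV}. They remain compatible with translation.

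\begin{Prop}\label{pars}
Let $v_1,\dots,v_4$ be pure tensors of norm $\lle1$ whose product has trivial central character. Suppose that $v_1,v_2\in\pi_2\cup\bar\pi_2$, and that either $v_3,v_4\in\pi_2\cup\bar\pi_2$ or $(v_3,v_4)\in\pi_3\times\bar\pi_3$. Let $\fc$ be prime to $S$. Suppose that for each $\fp^k\,\|\,\fc$ the vectors $v_1,v_3$ are spherical at one vertex of the tree, and $v_2,v_4$ at a vertex at distance $k$ from it. Then
$$\int^{\reg}_\X v_1v_2v_3v_4-\int_\gen\langle\Pi_\sigma(v_1v_2),\Pi_\sigma(\overline{v_3v_4})\rangle\,d\mu_P\lle\frac{\vartheta(\fc)^2}{\N\fc}.$$
\end{Prop}

\begin{proof}
If all four vectors are cuspidal, this is Parseval's formula, for the central character of $v_1v_2$. The difference is a sum of $\lle1$ products of two matrix coefficients.

Otherwise it is the estimate for the degenerate terms in \cite[\S\S5.2.6--5.2.12]{MV}. That estimate is written for particular vectors, so we recall why only our hypotheses are used. Deform the Eisenstein series among $v_2,v_4$ in flat sections, with parameters $s/2$ and $s$. The difference to be estimated is holomorphic near $s=0$. By \cite[\S4.3.8]{MV} it is a sum of at most eight Euler products. Their local factors are $\int_{n(F_v)\backslash G(F_v)}W_1W_2f_3f_4$, or the same with the two pairs exchanged. Here $f_i$ is the section defining $v_i$, or its image under the normalized intertwiner.

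Let $|s|\le\eps$. At $\fp^k\,\|\,\fc$ the local factor is $\ll\vartheta(\fp^k)\N\fp^{-k+O(k\eps)}$. This is \cite[Lemma 3.2.8]{MV}, whose proof uses $\theta$ only as a bound for the exponent of the representation at hand. At the other non-spherical places, and at $S$, apply Cauchy--Schwarz and \cite[3.2.3, 3.2.4, 3.2.7, \S4.1.8]{MV}. These bound the local factor by Sobolev norms of order $O(\eps)$, whose product is $Q^{O(\eps)}$. The remaining places give a partial Rankin--Selberg $L$-function at $1+O(s)$, divided by values of Hecke $L$-functions near $1$ and $2$. By \eqref{nons} and Siegel's theorem, this quotient has a pole of bounded order at $s=0$, with Laurent coefficients $\lle1$. Now take the constant term of the Laurent expansion.
\end{proof}

Let $\varphi,\varphi'\in\pi_2\cup\bar\pi_2$ be pure tensors of level $1$, tame of size $1$. For $g,g'$ of size $Q^{O(1)}$ we have
\begin{equation}\label{L2}
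\int_\gen\|\Pi_\sigma(\varphi^g\varphi'^{g'})\|^2d\mu_P\lle1.
\end{equation}
Indeed, two applications of the proposition, with $\fc=1$, reduce this to the case of the products $|\varphi|^2$ and $|\varphi'|^2$. That case is in \cite[\S4.4.1]{MV}.

Now take $\varphi,\varphi'\in\pi_2$. For $\ell=(\fp_1\fp_2)^e$, with $e\in\{1,2\}$, put
$$u_\ell=a(\varpi_{\fp_1}^{-e}\varpi_{\fp_2}^{-e}),\qquad\Phi_\ell=\varphi^{u_\ell}\bar\varphi'.$$
By \eqref{L2} and Lemma \ref{old}, for $\ell_0\mid\ell$,
\begin{equation}\label{mass}
\int_{\sigma\text{ of conductor }\ell_0\text{ outside }S}\|\Pi_\sigma\Phi_\ell\|^2d\mu_P\lle\frac{\vartheta(\ell/\ell_0)^2}{\N(\ell/\ell_0)}.
\end{equation}
By Leibniz's rule, \eqref{L2} also applies to the derivatives of $\Phi_\ell$. So the components of $\Pi_\sigma\Phi_\ell$ on which the archimedean Laplacian exceeds a suitable $Q^{o(1)}$ are negligible. Taking $Z$ large enough, we may therefore restrict to $\sigma\in\cF(\ell_0)$ for $\ell_0\mid\ell$, and use $\Sob(\Pi_\sigma\Phi_\ell)\lle\|\Pi_\sigma\Phi_\ell\|$.

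\subsection{The central value as an operator}
Put $\fn=\fp_1\fp_2$ and $M=\N\fn\asymp P^2$. Let $\eta_S=\eta_0*\eta_0^*$, where $\eta_0$ is a smooth probability density on $\GL_2(F_S)$. We take $\eta_0$ with derivatives $\lle1$, supported in a sufficiently small neighbourhood of $1$ of radius $Q^{-o(1)}$.

Define Schwartz functions $\eta_1,\eta_2$ on $M_2(\A^\fn)$, where the places dividing $\fn$ are omitted. Outside $S$ both are $1_{M_2(\mathcal O_v)}$. At $S$ the first is $\eta_S$, and the second is the Fourier transform of $\eta_S$ composed with the adjugate. Put
$$\cL_i=\int_{\GL_2(\A^\fn)}\eta_i(g)\,|\det g|\,V(M|\det g|)\,g\,dg,\qquad V(x)=\int_{(2)}x^se^{s^2}\frac{ds}{2\pi is}.$$
Note that $V(x)\ll_cx^c$ for every $c>0$. Let $\cL=\cL_1+w_\fn\cL_2$, where $w_\fn$ is the Weyl element at $\fp_1$ and $\fp_2$.

Let $\sigma$ be generic, of conductor $\fn^2$ outside $S$. On vectors that are centred at $\fn$ and spherical outside $S\fn$, we have
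\begin{equation}\label{op}
\cL=L^S(\sigma,1/2)\,\sigma(\eta_S)\ge0.
\end{equation}
To see this, consider the entire function
$$M^sL^S(\sigma,\tfrac12+s)\int\eta_S(g)|\det g|^{1+s}\sigma(g)\,dg.$$
Its integral against $e^{s^2}ds/(2\pi is)$ on $\Re s=2$ is $\cL_1$. Move the contour to $\Re s=-2$. The global and local functional equations \cite{GJ} turn the new integral into $-w_\fn\cL_2$.

\subsection{A cubic moment}
Let $B_\fn$ be the supremum of $L(\sigma)$ over $\cF(\fn^2)$.

\begin{Prop}\label{weyl}
We have $\E_\fn B_\fn^6\lle P^4$.
\end{Prop}

\begin{proof}
We shall use Huxley's large sieve \cite{Hu}. If $\alpha_\xi$ is supported on the integers of $F$ in a cube of volume $\Delta$, then
\begin{equation}\label{LS}
\sum_\fn\ \sum_{\chi\bmod\fn\text{ primitive}}\Bigl|\sum_\xi\alpha_\xi\chi(\xi)\Bigr|^2\ll(P^4+\Delta)\sum|\alpha_\xi|^2.
\end{equation}

If $\sigma=\chi\boxplus\bar\chi$, then $L(\sigma)=|L(\chi,1/2)|^2$, and $L(\chi,1/2)$ is given by sums of length $\lle P$. The dependence on $\chi_S$ can be separated at a cost $\lle1$. Applying \eqref{LS} to the fourth powers of these sums gives $\E_\fn\sup L(\sigma)^4\lle P^2$. Together with the convexity bound $L(\sigma)\lle P$, this suffices.

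Let $\sigma$ be cuspidal. Let $\phi$ be the diagonal translate of $\phi_\sigma$ that is centred at $\fn$, and put $\phi'=\sigma(\eta_S)\phi$. The Hecke integral of $\phi'$ is $Q^{o(1)}L(\sigma)$ in absolute value. By the Fourier expansion and \eqref{RS}, $\phi'(a(y))\lle(M/|y|)^{1/2}$, with rapid decay for $|y|$ beyond $MQ^{o(1)}$. Translating by $w$ gives the same bound with $1/y$ in place of $y$. Hence
$$L(\sigma)\lle M^{1/3}+\int_{M^{-1/3}\le|y|\le M^{1/3}}|\phi'(a(y))|\,d^\times y.$$

Compose $\cL$ with the two projectors attached to $\sigma$ in \S\ref{p2}. By \eqref{op} the result is a positive operator $\mathcal T$ on $L^2(\X)$. It has a continuous kernel $\mathcal K$, and so $|\mathcal T\phi(x)|^2\le\mathcal K(x,x)\langle\mathcal T\phi,\phi\rangle$. This reads $L(\sigma)|\phi'(x)|^2\lle\mathcal K(x,x)$. Writing out the kernel, we obtain
$$L(\sigma)^3\lle M+M\int_{M^{-1/3}\le|y|\le M^{1/3}}\int_{\A^\times/F^\times}|z|^2V(M|z|^2)\,|\Sigma|\,d^\times z\,d^\times y,$$
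where
$$\Sigma=\sum_{\gamma\in M_2(F)}\bigl((\eta_1\pm\eta_2)\otimes k_1\otimes k_2\bigr)\bigl(z\,a(y)^{-1}\gamma\,a(y)\bigr)$$
and $k_i$ is the function of \S\ref{p2}, lifted to $M_2(\mathcal O_{\fp_i})$. Only invertible $\gamma$ occur. Put $H=1/|z|$. Only the range $1\lle H\lle P$ matters, and it suffices to prove
\begin{equation}\label{Sig}
\E_\fn\max_{k_1,k_2}|\Sigma|^2\lle H^4.
\end{equation}

We may take $y,z$ supported at $S$, with bounded finite parts and balanced archimedean parts. After clearing a denominator $\lle1$, the entries $a,b,c,d$ of $\gamma$ are integers in cubes of volumes $\lle H$, $H|y|$, $H/|y|$, $H$.

If $c=0$, Lemma \ref{ff} gives $k_1k_2(\gamma)\ll\N(\fn,b)/M$. These terms contribute $\lle H^2(1+H|y|/M)\lle H^2$. The other terms with a zero entry are bounded in the same way. When $abcd\ne0$, the same lemma lets us replace $k_1k_2$ by $k_1^*k_2^*$, with a total error $\lle H^4/P^2\lle H^2$. By Cauchy--Schwarz, the square of what remains is
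$$\ll P^{-2}\sum_{\chi\bmod\fn\text{ primitive}}\Bigl|\sum_\gamma(\eta_1\pm\eta_2)_S\bigl(z\,a(y)^{-1}\gamma\,a(y)\bigr)\,\chi(ad)\bar\chi(bc)\Bigr|^2.$$
This no longer depends on $k_1,k_2$. Separate the four variables by Fourier inversion. The inner sum becomes a product of two character sums, over $ad$ and over $bc$. Each is over a cube of volume $\lle H^2$, with coefficients $\lle1$. Apply Cauchy--Schwarz, and then \eqref{LS} to the square of each sum. The average over $\fn$ is $\lle P^{-4}(P^4+H^4)H^4\lle H^4$. This proves \eqref{Sig}.
\end{proof}

\subsection{A first moment}
Put $A_\fn=\int_{\cF(\fn^2)}\|\Pi_\sigma\Phi_{\fn^2}\|^2L(\sigma)\,d\mu_P$.

\begin{Prop}\label{first}
We have $\E_\fn A_\fn^2\lle1$.
\end{Prop}

\begin{proof}
Let $\Phi$ be the centred translate of $\Phi_{\fn^2}$, and write $\Phi_\sigma=\Pi_\sigma\Phi$. By the remark after \eqref{mass} and the smallness of the support of $\eta_S$, we have $\|\Phi_\sigma\|^2\ll\langle\sigma(\eta_S)\Phi_\sigma,\Phi_\sigma\rangle$ up to a negligible error. So, by \eqref{op}, $A_\fn$ is $\lle$ the integral of $\langle\cL\Phi_\sigma,\Phi_\sigma\rangle$ over all $\sigma$ of conductor $\fn^2$ outside $S$.

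On any generic $\sigma$ we have $\|\cL_i\|\lle M^{1/2}\asymp P$. This follows from \eqref{RS} on moving the contour in $V$ to $\Re s=1/2+\eps$. By \eqref{mass}, the smaller conductors would contribute $\lle\vartheta(\fp_1)^2+\vartheta(\fp_2)^2$, which has mean square $\lle1$. We may therefore integrate over the whole generic spectrum.

Let $g\in\GL_2(\A^\fn)$, and let $\fc$ be the ratio of its elementary divisors outside $S$. We may assume that $g$ has size $Q^{O(1)}$. Consider
$$I(g)=\int_\gen\langle g\Phi_\sigma,\Phi_\sigma\rangle\,d\mu_P.$$
With $u=u_{\fn^2}$, Proposition \ref{pars} identifies $I(g)$ with
$$\int^\reg(\varphi^{gu}\bar\varphi'^{g})(\bar\varphi^{u}\varphi')=\int^\reg(\varphi^g\bar\varphi)^u\,(\bar\varphi'^{g}\varphi'),$$
up to an error $\lle\vartheta(\fn)^4M^{-2}\le M^{-1}$. Apply the proposition again, to the second grouping. The products $\Theta=\varphi^g\bar\varphi$ and $\Theta'=\varphi'^g\bar\varphi'$ are spherical at $\fn$ and do not depend on it. Hence
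\begin{equation}\label{Ig}
I(g)\lle\frac{\vartheta(\fc)^2}{\N\fc}+\frac1M+\frac1M\int_\gen\vartheta_\tau(\fn)^2\,\|\Pi_\tau\Theta\|\,\|\Pi_\tau\Theta'\|\,d\mu_P(\tau).
\end{equation}
The element $w_\fn$ exchanges the two ends of the segments at $\fp_1$ and $\fp_2$. So $I(w_\fn g)$ satisfies the same bound, with $\Theta=\varphi^g\varphi'$ and $\Theta'=\varphi'^g\varphi$.

By \eqref{RS}, \eqref{L2} and Minkowski's inequality, the last two terms of \eqref{Ig} have root mean square $\lle P^{-2}$ over $\fn$. To integrate these terms in $g$, use $V(x)\ll x^{1+\eps}$ and $\int|\eta_i|\,|\det g|^{2+\eps}dg\lle1$. To integrate the first term, use $V(x)\ll x^\eps$ and
$$\int|\eta_i(g)|\,|\det g|^{1+\eps}\,\frac{\vartheta(\fc)^2}{\N\fc}\,dg\lle\sum_\fc\frac{\vartheta(\fc)^2}{\N\fc^{1+\eps/2}}\lle1.$$
The integral at $S$ converges because $|\det g|^{\eps-1}$ is locally integrable on $M_2(F_S)$. Both contributions are $\lle P^{2\eps}$ for every $\eps>0$.
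\end{proof}

Propositions \ref{weyl} and \ref{first}, with H\"older's inequality, give
\begin{equation}\label{six}
\E_\fn\int_{\cF(\fn^2)}\|\Pi_\sigma\Phi_{\fn^2}\|^2L(\sigma)^2d\mu_P\le\E_\fn A_\fn B_\fn\lle P^{2/3}.
\end{equation}

\section{Proof of the theorems}

\subsection{Character twists on average over the level}
Fix $i,j\in\{0,1,2\}$, not both zero. Let $\cD$ be the set of ideals $\fp_1^i\fp_2^j$, and put $Y=P^{i+j}$.

\begin{Theorem}\label{twist}
Let $\omega$ be a unitary Hecke character, unramified at $\cP$, of analytic conductor $T$. Let $R$ be a fixed positive power of $Q$, and let
$$J\succcurlyeq\max\bigl(YR,\ T^{1/4},\ Y^{3/4}R^{3/2}\bigr).$$
Then
$$\E_{\ell\in\cD}\int_{\cF(\ell)}|L(\sigma\otimes\omega,\tfrac12)|^2d\sigma\lle\frac T{|\cD|R}+T^{1/2+\theta/3}J+T^{2\theta/3}J^2.$$
\end{Theorem}

The proof occupies the rest of \S5.1. Put $\cE=T^{-1/2+\theta/3}J$.

\subsubsection{Duality}
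Let $S'$ consist of $S$ and the ramified places of $\omega$. Define a function $\kappa=\bar\omega_{S'}\kappa_0$ on $F_{S'}$. Here $\kappa_0$ is $1_{\mathcal O_v^\times}$ at the finite places, and a fixed non-negative bump function supported in $1/2\le|y|\le2$ at infinity. Put
$$\Lambda_y(f)=\sum_{h\in F^\times}W_f(hy)\kappa(hy),\qquad\Lambda(f)=\int_{\A^\times/F^\times}\Lambda_y(f)\,\omega(y)\,V_1(N|y|)\,d^\times y,$$
where $V_1$ generates a smooth dyadic partition of unity. Unfolding gives
$$\Lambda(\phi_\sigma)=\sum_{(\fm,S')=1}\frac{\lambda_\sigma(\fm)\omega(\fm)}{\N\fm^{1/2}}\,V_2\Bigl(\frac{\N\fm}N\Bigr),$$
where a constant multiple of $V_2$ again generates a partition of unity.

Since $C(\sigma\otimes\omega)\lle YT^2$, the approximate functional equation \cite{Ha} reduces us to these sums, with $1\ll N\lle TY^{1/2}$. In this reduction $\omega$ is replaced by $\omega|\cdot|^{is}$ with $s\lle1$, which changes $T$ only by a factor $Q^{o(1)}$.

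Given coefficients $c(\sigma)$, put $\Psi_\ell=\int_{\cF(\ell)}c(\sigma)\phi_\sigma\,d\sigma$ and $\Psi=\sum_{\ell\in\cD}\Psi_\ell$. Then $\Psi_\ell$ has level $\ell$ and is tame of size $s_\ell$, where $s_\ell^2=\int_{\cF(\ell)}|c|^2d\sigma$. Normalize so that $\sum s_\ell^2=1$. The $\Psi_\ell$ are orthogonal, so $\|\Psi\|\lle1$. By duality it suffices to show that
\begin{equation}\label{goal}
|\Lambda(\Psi)|^2\lle T\bigl(R^{-1}+|\cD|(\cE+\cE^2)\bigr).
\end{equation}

\subsubsection{Removing the character}
By Fourier inversion, $\Lambda_y(f)=\int\hat\kappa(x)f(a(y)n(x))\,dx$. The constant term does not contribute, since $\kappa(0)=0$. The function $\hat\kappa$ is a product of Gauss sums. By \cite[\S3.1.13, Lemma 3.1.14]{MV}, there is $t$ as in \S\ref{sparse}, with $|t|=TQ^{o(1)}$, such that $\hat\kappa(x)\lle T^{-1/2}\beta(x/t)$ apart from a negligible tail. We may now redefine $T$ as $|t|$. For $f$ of level prime to $S'$, and $|y|\ll1$, we obtain
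\begin{equation}\label{CS}
|\Lambda_y(f)|^2\lle T\,\mu_y(\operatorname{supp}f)\,\mu_y(|f|^2),\qquad|\Lambda_y(f)|^2\lle|y|^{-1}\nu_y(|f|^2).
\end{equation}
The second bound holds by Parseval, because the sum over $h$ has $\lle|y|^{-1}$ terms.

Write $1=\varrho_0+\sum_U\varrho_U$, with $U\ge R$ dyadic. Here $\varrho_0$ and $\varrho_U$ are smooth functions of the height, supported on $\Ht\ll R$ and $\Ht\asymp U$ respectively. Points $n(x)a(y)$ with $|y|\asymp1/N$ have height $\ll N$, so only $U\ll N$ matters. We prove \eqref{goal} for each piece of $\Psi$.

Let $k(\ell,\ell')\in\{0,1,2\}$ be the number of primes common to $\ell$ and $\ell'$. For each $\ell$, the value $k$ occurs for a proportion $\lle P^{-k}$ of the $\ell'$. Hence
\begin{equation}\label{schur}
\sum_{\ell,\ell'}P^{k(\ell,\ell')}s_\ell s_{\ell'}\lle|\cD|.
\end{equation}

\subsubsection{The low part}
Let $\fr$ run over the primes of norm in $[R,2R]$ outside $S'\cup\cP$. We may assume that there are $\succcurlyeq R$ of them, after multiplying $R$ by $8$ if necessary. We have $\Lambda_y(f)=\Lambda_{y\varpi_\fr}(f^{a(\varpi_\fr^{-1})})$. Change variables in $\Lambda$, average over $\fr$, and separate $\N\fr$ from $V_1$ by Mellin inversion. It then suffices to bound $\Lambda_y(f)$, where
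$$f=\E_\fr\,c_\fr(\varrho_0\Psi)^{a(\varpi_\fr^{-1})},\qquad|c_\fr|=1,\qquad N':=|y|^{-1}\asymp NR.$$

Each $\Psi_\ell$ has zero average over $K_\fp$ for $\fp\mid\ell$, and $\varrho_0$ is $K_\fp$-invariant. So $\mathscr P(\varrho_0\Psi)=0$, and Lemma \ref{mix} gives $\|f\|^2\lle1/R$.

Expand $|f|^2$ into products
$$f_{\ell,\ell',\fr,\fr'}=(\varrho_0\Psi_\ell)^{a(\varpi_\fr^{-1})}\,(\varrho_0\bar\Psi_{\ell'})^{a(\varpi_{\fr'}^{-1})}.$$
Their levels have norm $\ll Y^2R^2$. Let $g$ be the average of $|\varrho_0\Psi_\ell|^2$ over the $K_\fp$ with $\fp\mid\ell$ and $\fp\nmid\ell'$, and define $g'$ symmetrically. Then
$$\E_{\fr,\fr'}\|f_{\ell,\ell',\fr,\fr'}\|^2=\bigl\langle\E_\fr\,g^{a(\varpi_\fr^{-1})},\ \E_\fr\,g'^{a(\varpi_\fr^{-1})}\bigr\rangle.$$
We have $\|g\|_1\lle s_\ell^2$, and \eqref{sup} gives $\|g\|_\infty\lle RP^{2k}s_\ell^2$, with $k=k(\ell,\ell')$. By Lemma \ref{mix}, the last display is therefore $\lle P^{2k}s_\ell^2s_{\ell'}^2$. The same argument applies to derivatives. With \eqref{schur}, this gives
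$$\sum_{\ell,\ell'}\E_{\fr,\fr'}\,\Sob(f_{\ell,\ell',\fr,\fr'})\lle|\cD|.$$

Now apply \eqref{fc} and Proposition \ref{equi} to each product, noting that $N'/T\lle Y^{1/2}R$. The main terms add up to $\mathscr P(|f|^2)\lle1/R$. Thus
$$\nu_y(|f|^2)\lle R^{-1}+|\cD|YR\,N'^{-1/2},\qquad\mu_y(|f|^2)\lle\nu_y(|f|^2)+|\cD|\cE.$$
Since $YR\,T^{-1/2}\lle\cE$, we obtain \eqref{goal} from the first bound in \eqref{CS} when $N'\ge T$, and from the second when $N'<T$.

\subsubsection{The high part}
Let $f=\varrho_U\Psi$. We do not amplify, and we write $N=|y|^{-1}$. By \eqref{sup}, the product $\varrho_U^2\Psi_\ell\bar\Psi_{\ell'}$ is tame of size $U^{1/2}P^ks_\ell s_{\ell'}$. Put $\cE'=\cE$ if $N\ge T$, and $\cE'=0$ otherwise. As above,
$$\nu_y(|f|^2)+\mu_y(|f|^2)\lle1+|\cD|U^{1/2}\bigl(YN^{-1/2}+\cE'\bigr).$$
The set $\Ht\asymp U$ has a smooth majorant of level $1$, with integral $\ll1/U$, which is tame of size $U^{-1/2}$. Apply \eqref{fc} and Proposition \ref{equi} to it. Since $U\ll N$, we get
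$$\mu_y(\operatorname{supp}f)\lle U^{-1}+U^{-1/2}\cE'.$$
If $N\ge T$, then \eqref{CS} gives
$$|\Lambda_y(f)|^2\lle T\,(U^{-1}+U^{-1/2}\cE)(1+|\cD|U^{1/2}\cE).$$
If $N<T$, it gives
$$|\Lambda_y(f)|^2\lle\min(N,T/U)\bigl(1+|\cD|Y(U/N)^{1/2}\bigr)\lle T/U+|\cD|YT^{1/2}.$$
Both bounds imply \eqref{goal}, because $U\ge R$. This proves Theorem \ref{twist}. \qed

\subsection{Rankin--Selberg $L$-functions}
Theorems \ref{T1} and \ref{T2} will follow from the next statement.

\begin{Prop}\label{main}
Let $\pi_1$ be cuspidal, with $Q=C(\pi_1)$, and let $\pi_2$ be as in \S\ref{prod}. Let $\omega$ be the inverse of the product of their central characters, and assume \eqref{nons}. Then $L(\pi_1\otimes\pi_2,1/2)\lle Q^{1/2-\delta}$.
\end{Prop}

Put $T=C(\omega)\lle Q$ and $P=Q^{2\delta}$. Since $\theta\le1/8$,
\begin{equation}\label{num}
P^{22/3}=Q^{1/2-\theta/3},\qquad Q^{1/4}\le P^4,\qquad P^{14/3}\le Q^{1/2-5\theta/3}.
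\end{equation}

\subsubsection{Test vectors}
By \cite[Prop.~3.6.1, Prop.~3.7.1 and its corollary, \S5.2.2]{MV}, there are pure tensors $\varphi_1\in\pi_1$, $\varphi\in\pi_2$ and $E\in1\boxplus\omega$, of norm one, with the following properties.
\begin{itemize}
\item[-] They are spherical at the finite places where all the data are unramified. The vector $\varphi$ has level $1$ and is tame of size $1$.
\item[-] We have $L(\pi_1\otimes\pi_2,1/2)\lle Q^{1/2}\bigl|\int_\X\varphi_1\varphi E\bigr|$.
\item[-] Let $\phi_v$ lie in a local component of a generic $\sigma$. The normalized trilinear form on $\phi_v\otimes E_v\otimes\bar E_v$ is bounded by a local Sobolev norm of $\phi_v$ times
$$C(\pi_{2,v})^{O(1)}\,C(\pi_{1,v})^{-1/2+\eps}\bigl(C(\pi_{1,v})/C(\omega_v)\bigr)^\theta.$$
\end{itemize}

If $\pi_2$ is cuspidal, put $\Xi=\varphi E$. Otherwise choose an unramified place $v_0$ of norm $\lle1$, and add it to $S$. In that case let $\Xi$ be the convolution of $\varphi E$ with the measure at $v_0$ constructed in \cite[\S4.3.7]{MV}. This measure has bounded mass, is supported on elements of size $\lle1$, and acts on $\varphi_1$ by a scalar $\gg1$. In both cases $\Xi$ decays rapidly. It is orthogonal to the one-dimensional representations, since $\pi_2$ is not a twist of $1\boxplus\bar\omega$. We must show that $|\int\varphi_1\Xi|^2\lle1/P$.

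\subsubsection{Amplification}
At an unramified prime $\fp$ of norm $q$, let $h_\fp=q^{e/2}\int_{K_\fp}k\,a(\varpi_\fp^{-e})\,dk$. Put $\lambda=|\lambda_{\pi_1}(\fp)|$. The eigenvalue of $h_\fp$ on $\bar\varphi_1$ has absolute value $\frac q{q+1}\lambda$ if $e=1$, and $\frac q{q+1}|\lambda^2-1-q^{-1}|$ if $e=2$. As in \cite{DFI}, one of these is at least $1/3$. So we can choose $e$, and a set $\cP$ of unramified primes as in Section 4, on which the eigenvalue is at least $1/3$. With $\ell=(\fp_1\fp_2)^e$, Cauchy--Schwarz gives
$$\Bigl|\int\varphi_1\Xi\Bigr|^2\lle P^{-1}\E_\fp\|h_\fp\Xi\|^2+\E_{\fp_1,\fp_2}\,\N\ell^{1/2}\,|\langle\Xi^{u_\ell},\Xi\rangle|.$$
By \eqref{RS}, the first term is $\lle P^{-1}\|\Xi\|^2$.

The inner product $\langle\Xi^{u_\ell},\Xi\rangle$ is a combination, of bounded mass and independent of $\ell$, of integrals $\int^\reg\Phi_\ell\,E^{u_\ell u_0}\bar E$. Here $u_0\in\GL_2(F_{v_0})$ has size $\lle1$, with $u_0=1$ in the cuspidal case, and $\Phi_\ell$ is formed from the pair $(\varphi^{u_0},\varphi)$. Fix $u_0$ and apply Proposition \ref{pars}.

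By the triple product formula \cite[\S4.4]{MV}, the period of a vector in $\sigma$ against $E^{u_\ell u_0}\bar E$ is a product of local forms times
$$Q^{o(1)}\,L(\sigma)\,|L(\sigma\otimes\omega,\tfrac12)|\,L^*(\sigma,\Ad,1)^{-1/2}.$$
We bound the local forms by Lemma \ref{old}(3) at $\fp_1$ and $\fp_2$, trivially at $v_0$, and by the third property above elsewhere. The contribution of $u_0$ to $\N\ell^{1/2}|\langle\Xi^{u_\ell},\Xi\rangle|$ is then
\begin{equation}\label{dual}
\lle\frac{\vartheta(\ell)^2}{\N\ell^{1/2}}+\sum_{\ell_0\mid\ell}\mathcal M(\ell,\ell_0),
\end{equation}
where
$$\mathcal M(\ell,\ell_0)=\frac{(Q/T)^\theta}{Q^{1/2}}\int_{\cF(\ell_0)}\|\Pi_\sigma\Phi_\ell\|\,\frac{L(\sigma)\,|L(\sigma\otimes\omega,\frac12)|}{L^*(\sigma,\Ad,1)^{1/2}}\,d\mu_P.$$

By \eqref{RS}, the first term of \eqref{dual} has average $\lle P^{-e}$. The dual form of \eqref{fa} gives $\int_{\cF(1)}d\sigma\lle1$. So convexity and \eqref{mass} give $\mathcal M(\ell,1)\lle\vartheta(\ell)\N\ell^{-1/2}$, which also has average $\lle P^{-e}$. The same argument with $\ell=1$ shows that $\|\Xi\|\lle1$.

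\subsubsection{The ramified terms}
Let $\ell_0=\fp_1^i\fp_2^j\ne1$, and let $\cD$ be the corresponding set of ideals. Put
$$\mathcal N=\E_{\fp_1,\fp_2}\int_{\cF(\ell_0)}\|\Pi_\sigma\Phi_\ell\|^2L(\sigma)^2d\mu_P.$$
Apply Cauchy--Schwarz and Theorem \ref{twist}, with some $J\le P^{14/3}$. Using $1\le T\lle Q$, and then \eqref{num}, we get
\begin{align*}
\bigl(\E\,\mathcal M(\ell,\ell_0)\bigr)^2&\lle\mathcal N\Bigl(\frac1{|\cD|R}+Q^{-1/2+\theta/3}J+Q^{-1+2\theta}J^2\Bigr)\\
&\lle\mathcal N\Bigl(\frac1{|\cD|R}+\frac J{P^{22/3}}\Bigr).
\end{align*}

If $i=j=2$, then $\mathcal N\lle P^{2/3}$ by \eqref{six}, and $|\cD|\succcurlyeq P^2$. Take $R=P^{2/3}$ and $J=P^{14/3}$. The right side is $\lle P^{-2}$.

Otherwise $Y\le P^3$, and we may take $R=P$ and $J=P^4$. Convexity, \eqref{mass} and \eqref{RS} give $\mathcal N\lle P^{3(i+j)/2-2e}$. This is at most $P$ in every case, and at most $1$ if $ij=0$. Hence $\mathcal N\lle\min(P,|\cD|/P)$, and the right side is again $\lle P^{-2}$.

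So every term of \eqref{dual} has average $\lle1/P$. This proves Proposition \ref{main}. \qed

\subsubsection{Conclusion}
If $\pi$ or $\pi_1$ is not cuspidal, both theorems follow from the Burgess bound $L(\pi_2\otimes\chi,1/2)\ll C(\pi_2)^{O(1)}C(\chi)^{3/8+\eps}$ of \cite{Y1}, which includes the case $\pi_2=1\boxplus1$. If $\pi_2$ is not cuspidal, Theorem \ref{T2} follows from Theorem \ref{T1}. So we may assume that all the representations in the statements are cuspidal.

Suppose that one of the theorems fails for some $\eps$, for every constant and every $A$. By convexity, it then fails along a sequence with $Q\to\infty$ and $C(\pi_2)=Q^{o(1)}$. Let $D(s)$ be $L(\pi,1/2+s)$ or $L(\pi_1\otimes\pi_2,1/2+s)$, as appropriate. If $D$ has a pole at $s_0$, replace it by $(1-s/s_0)D(s)$.

Let $m$ be the maximum of $|D(s)e^{s^2}|$ on $\Re s=0$. We may assume that $m\ge1$, so the maximum is attained at some $s\lle1$. By Phragm\'en--Lindel\"of, $D(s)e^{s^2}\ll m$ for $|\Re s|\le1/\log Q$. Hence its derivative on $\Re s=0$ is $O(m\log Q)$. It follows that $|D(s)|\ge m/2\ge|D(0)|/2$ on an imaginary interval $I$ of length $\gg1/\log Q$, on which $s\lle1$.

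Take $z_0=i/\log^2Q$. Choose $s$ with $s\pm z_0\in I$ such that \eqref{nons} holds after twisting by $|\cdot|^s$. This is possible, because \eqref{nons} excludes only an interval of length $O(|z_0|)$. Proposition \ref{main}, applied to $\pi_1|\cdot|^s$ and $\pi_2$, gives $D(0)\lle Q^{1/2-\delta}$ in the case of Theorem \ref{T2}. Applied to $\pi|\cdot|^s$ and $|\cdot|^{z_0}\boxplus|\cdot|^{-z_0}$, it gives
$$|D(0)|^2\ll|D(s+z_0)D(s-z_0)|\lle Q^{1/2-\delta}$$
in the case of Theorem \ref{T1}. Either bound contradicts the choice of the sequence. \qed

\begin{thebibliography}{BHM}
\bibitem[BB]{BB} V. Blomer and F. Brumley, On the Ramanujan conjecture over number fields, \emph{Ann. of Math.} 174 (2011).
\bibitem[BHM]{BHM} V. Blomer, G. Harcos and Ph. Michel, Bounds for modular $L$-functions in the level aspect, \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).
\bibitem[BK1]{BK1} V. Blomer and R. Khan, Twisted moments of $L$-functions and spectral reciprocity, \emph{Duke Math. J.} 168 (2019).
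\bibitem[BK2]{BK2} V. Blomer and R. Khan, Uniform subconvexity and symmetry breaking reciprocity, \emph{J. Funct. Anal.} 276 (2019).
\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, The second moment of twisted modular $L$-functions, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem[Br]{Br} F. Brumley, Second order average estimates on local data of cusp forms, \emph{Arch. Math.} 87 (2006).
\bibitem[CI]{CI} J. B. Conrey and H. Iwaniec, The cubic moment of central values of automorphic $L$-functions, \emph{Ann. of Math.} 151 (2000).
\bibitem[DFI]{DFI} W. Duke, J. Friedlander and H. Iwaniec, The subconvexity problem for Artin $L$-functions, \emph{Invent. Math.} 149 (2002).
\bibitem[DK]{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent. Math.} 139 (2000).
\bibitem[GJ]{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.
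\bibitem[Gu]{Gu} J. Guo, On the positivity of the central critical values of automorphic $L$-functions for $\GL(2)$, \emph{Duke Math. J.} 83 (1996).
\bibitem[Ha]{Ha} G. Harcos, Uniform approximate functional equation for principal $L$-functions, \emph{Int. Math. Res. Not.} (2002).
\bibitem[HM]{HM} G. Harcos and Ph. Michel, The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points II, \emph{Invent. Math.} 163 (2006).
\bibitem[HPY]{HPY} Y. Hu, I. Petrow and M. P. Young, The cubic moment of $L$-functions for specified local component families, arXiv:2506.14741.
\bibitem[HY]{HY} P. Humphries and L. Yang, Rankin--Selberg subconvexity via spectral reciprocity, arXiv:2606.11451.
\bibitem[Hu]{Hu} M. N. Huxley, The large sieve inequality for algebraic number fields, \emph{Mathematika} 15 (1968).
\bibitem[KY]{KY} E. M. K\i ral and M. P. Young, The fifth moment of modular $L$-functions, \emph{J. Eur. Math. Soc.} 23 (2021).
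\bibitem[LR]{LR} E. Lapid and S. Rallis, On the nonnegativity of $L(\frac12,\pi)$ for $\mathrm{SO}_{2n+1}$, \emph{Ann. of Math.} 157 (2003).
\bibitem[Mi]{Mi} Ph. Michel, The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points, \emph{Ann. of Math.} 160 (2004).
\bibitem[MV]{MV} Ph. Michel and A. Venkatesh, The subconvexity problem for $\GL_2$, \emph{Publ. Math. IH\'ES} 111 (2010). Numbering as in arXiv:0903.3591.
\bibitem[PY]{PY} I. Petrow and M. P. Young, The Weyl bound for Dirichlet $L$-functions of cube-free conductor, \emph{Ann. of Math.} 192 (2020).
\bibitem[Ve]{Ve} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} 172 (2010).
\bibitem[Wu1]{Wu1} H. Wu, Burgess-like subconvex bounds for $\GL_2\times\GL_1$, \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem[Wu2]{Wu2} H. Wu, Explicit subconvexity for $\GL_2$ (2022). The exponent is quoted from \cite{Y2}.
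\bibitem[WX]{WX} H. Wu and P. Xi, A uniform Weyl bound for $L$-functions of Hilbert modular forms, arXiv:2302.14652.
\bibitem[Y1]{Y1} L. Yang, Relative trace formula and twisted $L$-functions: the Burgess bound, arXiv:2305.10719.
\bibitem[Y2]{Y2} L. Yang, Symmetric spectral reciprocity for $\GL(2)$ and uniform subconvexity, arXiv:2607.04476.
\end{thebibliography}

\end{document}
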